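\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Rq}[Th]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathscr{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\ua}{\underline{\alpha}}
\newcommand{\hv}{\widehat{v}}
\newcommand{\lw}{\lessapprox}
\newcommand{\gw}{\gtrapprox}

\title{Modified scattering for the Vlasov-Maxwell system with a large distribution function in a strong constant electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large time behavior of the three-dimensional relativistic Vlasov-Maxwell system in a constant electric field, possibly accompanied by a parallel magnetic field. No symmetry is assumed, and only the ratio of the distribution function to the applied electric field has to be small. Thus any smooth compactly supported plasma, of arbitrary size, is covered once the applied field is strong enough.

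All the particles become ultra-relativistic and form a beam of bounded length. The distribution function converges uniformly along explicit logarithmic modifications of the uniformly accelerated trajectories. The correction acts on the momentum instead of the position: a particle loses the energy $\frac{\lambda}{2\pi}\log t$, where $\lambda$ is the limiting line density of the beam at its location. Accordingly, the energy of the self-consistent field diverges like $\frac{1}{2\pi}\|\lambda\|_{L^2}^2\log t$.
\end{abstract}

\tableofcontents

\section{Introduction}

A collisionless plasma placed in a constant electromagnetic field obeys
\begin{align}
&\partial_t f+\hv\cdot\nabla_x f+\big(\E e_3+b\,\E\,\hv\times e_3+E+\hv\times B\big)\cdot\nabla_v f=0, \label{VM1}\\
&\nabla_x\cdot E=\rho,\qquad \partial_tE=\nabla_x\times B-j,\qquad \nabla_x\cdot B=0,\qquad \partial_tB=-\nabla_x\times E. \label{VM2}
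\end{align}
Here
\begin{itemize}
\item $f(t,x,v)\geq0$, with $(x,v)\in\R^3\times\R^3$, describes one species of particles of unit mass and charge;
\item $v^0=\sqrt{1+|v|^2}$, $\hv=v/v^0$, $\rho=\int f\dr v$ and $j=\int\hv f\dr v$;
\item $F=(E,B)$ is the self-consistent field;
\item $(\E e_3,b\,\E e_3)$, with $\E>0$ and $b\in\R$, is the applied field.
\end{itemize}
A Lorentz transformation brings any constant field to this form, unless it is null or purely magnetic in some frame. The applied field solves the vacuum equations, so \eqref{VM1}-\eqref{VM2} is the usual Vlasov-Maxwell system for a total field which does not decay at infinity.

\subsection{Asymptotics without an applied field}

When $\E=0$, small solutions are global and disperse \cite{GS87,Big20,Wang}. Wei and Yang \cite{WY} removed the smallness of the Maxwell field. Bigorgne \cite{Big} proved that, if $f$ is small and $F$ decays like $|x|^{-2}$, then $F$ has a radiation field and $f$ converges along logarithmic corrections of the free trajectories. See also \cite{PB,Breton,MPB}, and \cite{BigMap} for the scattering map. Decay is also known near neutral or spherically symmetric solutions \cite{GSc,Rein}.

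Global existence for large data and one species has recently been established in \cite{OAI}. That theorem does not describe the solution at late times, and the large data asymptotics are listed as an open problem in \cite{MPB}.

\subsection{Applied fields}

Modified scattering in an external force has been studied for the Vlasov-Poisson system with a repulsive harmonic potential, for small data in dimension two \cite{BVV} and for large data in dimension one \cite{Huang}. For the Vlasov-Maxwell system, Breton \cite{BretonPC} treats a point charge in spherical symmetry. We know of no earlier nonlinear scattering result for \eqref{VM1}-\eqref{VM2}.

The methods of \cite{Big,WY} do not apply here. They exploit the $t^{-3}$ decay of $\rho$ and the fact that particles move away from the light cone, at the price of powers of $v^0$. In our setting $v^0$ grows linearly, every particle stays at bounded distance from the light cone, and $\rho$ decays logarithmically or not at all.

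The field of a uniformly accelerated charge is a classical subject \cite{Boulware}. In accelerator physics, the longitudinal wake of a rigid beam with prescribed acceleration has been computed in \cite{GSSY,SH}. An energy loss proportional to the local current, and logarithmic in the energy gain, is known at that level. Formal ultra-relativistic expansions for a self-consistent charged fluid appear in \cite{BGT}. We prove such a law for the full nonlinear system and for all time.

\subsection{The main result}

The following statement summarizes Theorems \ref{Th1} and \ref{Th2}. It uses the six constants $(y,w,a,k)\in\R^2\times\R^2\times\R\times\R$ of the motion in the applied field, defined in \eqref{inv}. The first two describe the transverse motion, $a$ is the limit of $t-x^3$, and $k=v^3-\E t$. Let $g(t,y,w,a,k)$ be $f$ written in these variables.

\begin{Th}\label{Th0}
Fix $b$ and smooth data of any size, with $f_0$ compactly supported and $F_0$ decaying like $|x|^{-2}$ in the sense of \eqref{hyp}. If $\E$ is large enough, the solution is global and has the following properties.
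\begin{enumerate}
\item There is a continuous, compactly supported function $f_\infty$ such that, uniformly as $t\to\infty$,
$$g\big(t,y,w,a,k+\C(t,y,w,a)\big)\longrightarrow f_\infty(y,w,a,k).$$
The correction is given explicitly by \eqref{defC}, and satisfies
$$\C=-\frac{\lambda(a)}{2\pi}\log t+O(\log\log t),\qquad \lambda(a):=\int f_\infty\,\dr y\,\dr w\,\dr k.$$
\item The energy of the self-consistent field satisfies
$$\frac12\int_{\R^3}|F|^2(t,x)\,\dr x=\frac{\|\lambda\|^2_{L^2(\R)}}{2\pi}\log t+O(\log\log t).$$
\end{enumerate}
The same holds for every fixed $\E>0$, with $F_0$ of any size, if $f_0$ is small.
\end{Th}

\begin{Rq}
We do not solve the large data problem for $\E=0$, nor for a fixed weak applied field. The proof is perturbative in $\|f_0\|_{L^\infty}/\E$. Without that condition we only prove that almost every particle runs away (Proposition \ref{runaway}). The self-interaction is nevertheless not small: the coefficient $\lambda$ has integral $\int f_0\,\dr x\dr v$, whatever the value of $\E$.
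\end{Rq}

\begin{Rq}
Two conclusions of \cite{Big} fail here for every $f_0\neq0$. The momentum has no limit, even after subtracting $\E te_3$, and the energy of $F$ is unbounded.
\end{Rq}

\subsection{Structure of the paper}

Section \ref{Sec2} contains the notations and the precise statements. Section \ref{Sec3} treats the initial acceleration and sets up a bootstrap argument, which is closed in Section \ref{Sec4}. Derivatives are estimated in Section \ref{Sec5}, and modified scattering is proved in Section \ref{Sec6}. Section \ref{Sec7} concerns the energy.

\section{Preliminaries and detailed statement of the main result}\label{Sec2}

\subsection{Basic notations}

We write $x=(x_\perp,x^3)$ and identify $\R^2$ with $\mathbb{C}$. For a four-vector $V$, let $V^\pm=V^0\pm V^3$. In particular,
$$x^\pm=t\pm x^3,\qquad \partial_\pm=\tfrac12(\partial_t\pm\partial_3),\qquad v^\pm=v^0\pm v^3,\qquad v^+v^-=1+|v_\perp|^2.$$
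The Minkowski metric is $\eta=\mathrm{diag}(-1,1,1,1)$. For $\gamma\geq1$, set
$$\|V\|_\gamma:=\gamma^{-1}|V^+|+|V_\perp|+\gamma|V^-|.$$
This is uniformly equivalent to the Euclidean norm of $V$ after a boost along $e_3$. Working in the boosted frame and using $u^0-|\vec u|\geq1/(2u^0)$, one finds
\begin{equation}\label{boost}
|\eta(V,V')|\leq\|V\|_\gamma\|V'\|_\gamma,\qquad \|X\|_\gamma\lesssim\|u\|_\gamma\,|\eta(X,u)|,
\end{equation}
whenever $X$ is null and $u$ is a unit timelike vector.

We decompose a $2$-form $F=(E,B)$ into $E_3$, $B_3$ and
$$\alpha:=E_\perp+e_3\times B,\qquad \ua:=E_\perp-e_3\times B.$$
The field of a potential $A$ is $F^{\mu\nu}=\partial^\mu A^\nu-\partial^\nu A^\mu$. Then $E_i=F^{0i}$, while $\alpha_i=F^{-i}$ and $\ua_i=F^{+i}$ for $i=1,2$.

A dilation of spacetime changes the value of $\E$, so we assume $\E\geq1$. For $t\geq1$ we put
$$\Gamma:=\E t,\qquad L:=\log(2+\Gamma),\qquad \delta:=10^{-3}.$$
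We write $D_1\lesssim D_2$ if $D_1\leq CD_2$, and $D_1\lw D_2$ if $D_1\leq CL^CD_2$. In Theorem \ref{Th1} and Sections \ref{Sec3}-\ref{Sec4}, $C$ depends only on the number $\Lambda$ in \eqref{hyp}, and not on $\E$. In Theorem \ref{Th2} and Sections \ref{Sec5}-\ref{Sec7}, it may depend on $\E$ and on the solution.

\subsection{Quantities preserved along the linear flow}

The characteristics of \eqref{VM1} satisfy $\dot x=\hv$ and
\begin{equation}\label{char}
\begin{gathered}
v^0\dot v_\perp=-i(b\E+B_3)v_\perp+\tfrac12(v^+\alpha+v^-\ua),\\
v^0\dot v^+=(\E+E_3)v^++v_\perp\cdot\ua,\qquad v^0\dot v^-=-(\E+E_3)v^-+v_\perp\cdot\alpha.
\end{gathered}
\end{equation}
Let $\theta:=\log(v^+/2\E)$, $S(\theta):=\E^{-1}\int_0^\theta e^{-ib\vartheta}\dr\vartheta$ and $\Sigma(t):=S(\log t)$. Define
\begin{equation}\label{inv}
w:=e^{ib\theta}v_\perp,\qquad y:=x_\perp-S(\theta)w,\qquad a:=x^-+\frac{v^-}{\E},\qquad k:=v^3-\E t.
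\end{equation}
For each $t$, the map $(x,v)\mapsto(y,w,a,k)$ is a volume preserving diffeomorphism, and we set $g(t,y,w,a,k):=f(t,x,v)$. With $\mu:=(E_3+v_\perp\cdot\ua/v^+)/v^0$, we have $\dot\theta=\E/v^0+\mu$, so that
\begin{equation}\label{charinv}
\begin{aligned}
\dot w&=i\Big(b\mu-\frac{B_3}{v^0}\Big)w+e^{ib\theta}\,\frac{v^+\alpha+v^-\ua}{2v^0},&\qquad \dot y&=-\frac{\mu\,v_\perp}{\E}-S(\theta)\dot w,\\
\dot a&=\frac{v_\perp\cdot\alpha-v^-E_3}{\E v^0},&\qquad \dot k&=E_3+\frac{v_\perp\cdot(\ua-\alpha)}{2v^0}.
\end{aligned}
\end{equation}

\subsection{Complete version of the main result}

We consider smooth data $(f_0,F_0)$, with $f_0\geq0$, which satisfy the constraint equations and, for some $\Lambda\geq1$,
\begin{equation}\label{hyp}
\operatorname{supp}f_0\subset\{|x|+|v|\leq\Lambda\},\qquad \|f_0\|_{C^{10}}+\sum_{|\beta|\leq10}\sup_{x}\,\langle x\rangle^{2+|\beta|}|\partial_x^\beta F_0|\leq\Lambda,\qquad |b|\leq\Lambda.
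\end{equation}
Here $\langle x\rangle=(1+|x|^2)^{1/2}$. There is a unique smooth solution for as long as the momentum support stays bounded \cite{GS86}, see also \cite[Theorem 1.1]{LS}. Indeed, on a bounded time interval one may replace the applied field by a spatially compactly supported vacuum solution which agrees with it near the plasma.

\begin{Th}\label{Th1}
For every $\Lambda\geq1$ there is $\epsilon_0>0$ with the following property. Assume \eqref{hyp}, $\E\geq1$ and
$$\epsilon:=\|f_0\|_{L^\infty}\leq\epsilon_0\,\E,$$
which is automatic if $\E\geq\Lambda/\epsilon_0$. Then the solution is global and, for $t\geq1$, we have on the support of $f$
\begin{gather}
|x^-|\lesssim1,\qquad |x_\perp|+|v_\perp|\lw1,\qquad |k|\lw\Gamma^\delta,\qquad v^0\sim v^+\sim\Gamma,\label{supp}\\
|E_3|+|B_3|+t|\alpha|+\Gamma^{-1}|\ua|\lw t^{-1}\Gamma^\delta.\label{Fdecay}
\end{gather}
\end{Th}

\begin{Th}\label{Th2}
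Under the same assumptions there is a nonnegative $f_\infty\in C_c(\R^6)$, whose marginal $Q(y,w,a):=\int f_\infty\dr k$ is H\"older continuous of exponent $1/4$, such that the following holds for $t\geq3$.
\begin{itemize}
\item With
\begin{equation}\label{defC}
\C(t,y,w,a):=-\frac1{2\pi}\int_{\R^4}\log\bigg(\frac{t}{|y-y'+\Sigma(t)(w-w')|}\bigg)Q(y',w',a)\,\dr y'\dr w',
\end{equation}
the function $g_\C(t,y,w,a,k):=g(t,y,w,a,k+\C(t,y,w,a))$ is supported in a fixed compact set, and
$$\|g_\C(t,\cdot)-f_\infty\|_{L^1\cap L^\infty}\lesssim t^{-1/100}.$$
\item The charge density satisfies
$$\rho(t,x)=\int_{\R^2}Q\big(x_\perp-\Sigma(t)w,w,x^-\big)\dr w+O(t^{-1/4}).$$
The leading term is $O(\log^{-2}t)$ if $b=0$. If $b\neq0$, it is periodic in $\log t$ at fixed $(x_\perp,x^-)$.
\item With $\lambda(a):=\int Q\,\dr y\dr w$,
$$\frac12\|F(t,\cdot)\|_{L^2}^2=\frac{1}{2\pi}\|\lambda\|_{L^2}^2\log t+O(\log\log t).$$
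\end{itemize}
\end{Th}

\subsection{Key ingredients of the proof}

\subsubsection*{Rest frames}
The field emitted at time $s$ is estimated in the norm $\|\cdot\|_{\E s}$, that is, in a frame moving with the source. No power of $v^0$ is lost in this way. The transverse components of the kernel have a structure which lets us return to the frame of the receiver.

\subsubsection*{Two different times}
This yields $|\dot k|\lw t^{-1}\sup\rho$, while Liouville's theorem gives $\rho\lw\epsilon\sup(1+|k|)$. These two bounds do not close, because of the logarithms and because $\epsilon$ is not small. However, the field at time $t$ mostly depends on the distribution of $a$ at scale $1/t$. At that scale the distribution is frozen long before time $t$, so we can bound it at an earlier time, when the spread in $k$ was smaller. This gains a power of $\E t$.

\subsubsection*{The logarithmic correction}
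We only obtain $|\partial_ag|\lesssim t^{1+3\delta}$, but $a$ converges almost like $t^{-2}$. This suffices for the marginal of $g$ to have a H\"older limit. We then study the canonical momentum $k+A^3$. Half of the loss $\frac{\lambda}{2\pi}\log t$ comes from the growth of $A^3$. The other half comes from the charge which has crossed the backward light cone of the particle.

\subsection{Null properties of free waves}

\begin{Lem}\label{lin}
Let $t_0\in\{0,2\}$ and let $H$ be a closed $2$-form on $[t_0,\infty)\times\R^3$, with $\Box H_{\mu\nu}=0$ and $\langle x\rangle^{2+|\beta|}|\partial^\beta_{t,x}H|(t_0,x)\lesssim1$ for $|\beta|\leq3$. Then $|H|\lesssim(1+t)^{-1}$. Moreover, for $t\geq\max(1,t_0)$, $|x^-|\lesssim1$ and $\mathcal{D}\in\{1,t\partial_+,\partial_-,\partial_1,\partial_2\}$,
$$t|\mathcal{D}H|+t^2|\mathcal{D}\alpha(H)|\lesssim\langle x_\perp\rangle^2\log(2+t).$$
If $H$ solves the vacuum Maxwell equations, then $t^2|E_3(H)|$ obeys the same bound.
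\end{Lem}

\begin{proof}
Let $Z$ denote translations, rotations, boosts or the scaling vector field. Kirchhoff's formula gives (see \cite[Lemma 4.1]{WY} or \cite[Section 2.9]{Big})
$$|Z^\beta H_{\mu\nu}|\lesssim(1+t+|x|)^{-1}\langle t-|x|\rangle^{-1},\qquad|\beta|\leq2.$$
We may therefore assume that $t$, and so $x^+\sim t$, is large. The fields $x^+\partial_i+2x^i\partial_-$, for $i=1,2$, and $2x^+\partial_++x_\perp\cdot\nabla_\perp$ are linear combinations of the $Z$. For $x^3\geq0$ we have $|t-|x|-x^-|\leq|x_\perp|$, and hence
$$|\partial_+H|+|\nabla_\perp H|\lesssim\langle x_\perp\rangle^2(x^+)^{-2}\langle x^-\rangle^{-1}.$$
Faraday's law reads $\partial_-\alpha=\partial_+\ua-\nabla_\perp E_3$. We integrate it at fixed $(x^+,x_\perp)$ from $\{t=t_0\}$, where $|H|\lesssim(x^+)^{-2}$, and obtain the bound on $\alpha$. In vacuum, $2\partial_-E_3=\nabla_\perp\cdot\ua$ gives the bound on $E_3$ in the same way. For the derivatives, apply this argument to $\partial_\mu H$ and to the Lie derivative of $H$ along the boost $x^+\partial_+-x^-\partial_-$.
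\end{proof}

\section{The initial acceleration and the bootstrap assumption}\label{Sec3}

We assume the hypotheses of Theorem \ref{Th1}. Since $\epsilon\leq\Lambda$,
\begin{equation}\label{small}
\epsilon\,\E^{-p}\leq\Lambda\,\epsilon_0^{\,p}\qquad\text{for all }0<p\leq1.
\end{equation}

\subsection{Uniform bounds for bounded time}

\begin{Pro}\label{early}
If $\epsilon_0$ is small enough, the solution exists on $[0,2]$. On this interval $\|(F,\rho,j)\|_{H^{10}_x}\lesssim1$, and $|v_\perp|+|k|\lesssim1$ on the support of $f$.
\end{Pro}

\begin{proof}
Let $\rho_0=\rho(0,\cdot)$. Let $F^0$ solve the Maxwell equations with data $F_0$ and current $j^0=\rho_0(x-te_3)e_3$, so that $\|F^0\|_{H^3}\lesssim1$ on $[0,2]$. We work on an interval where $\|F-F^0\|_{H^3}\leq1$ and improve this bound.

On such an interval $\|F\|_{C^1}\lesssim1$. Hence, on the support of $f$,
$$|x|+|v_\perp|+|k|\lesssim1,\qquad v^0\sim1+\E t,\qquad|\hv-e_3|\lesssim(1+\E t)^{-1}.$$
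There, the Jacobian matrix of the applied force is an antisymmetric matrix plus $O(\E(1+\E t)^{-2})$, and its higher derivatives are $O(\E(1+\E t)^{-2})$. The antisymmetric part does not contribute to the evolution of the Euclidean norm of the tensor $\nabla^m_{x,v}f$, and $\int_0^2\E(1+\E t)^{-2}\dr t\leq1$. So $\|\nabla_{x,v}f\|_{L^\infty}\lesssim1$. As $f(t)$ is supported in a ball of radius $O(1)$, Moser's commutator estimate gives
$$\frac{\dr}{\dr t}\big(\|f\|_{H^{10}}+\|F\|_{H^{10}}\big)\lesssim\Big(1+\frac{\E}{(1+\E t)^2}\Big)\big(\|f\|_{H^{10}}+\|F\|_{H^{10}}\big).$$
This proves the $H^{10}$ bounds.

Along the characteristics, $|x(t)-x(0)-te_3|\lesssim\E^{-1}\log(2+\E)$. Testing $j-j^0$ against $C^1$ functions and using \eqref{small}, we get
$$\|j-j^0\|_{L^1_tH^{-3}_x}\lesssim\epsilon\,\E^{-1}\log(2+\E)\lesssim\epsilon_0^{1/2}.$$
Interpolation with the $H^{10}$ bound shows that $\|F-F^0\|_{H^3}\leq\|j-j^0\|_{L^1_tH^3_x}\leq1/2$ for small $\epsilon_0$.
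\end{proof}

\subsection{Decomposition of the field}

Extend $J=(\rho,j)$ to $t<0$ by $(\rho_0,0)$. This current is conserved. Its retarded potential is
$$A(t,x):=\frac1{4\pi}\int_{\R^3}J(t-|x-x'|,x')\frac{\dr x'}{|x-x'|}.$$
Let $F^{\mathrm{in}}$ be the difference between $F$ and the field of $A$. It is the vacuum solution whose data are $F_0$ minus the Coulomb field of $\rho_0$, so Lemma \ref{lin} applies to it.

Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $t_1\geq1$, let $A_{t_1}$ be the retarded potential of $\chi(t/t_1)J$. We denote by $G$ the field of $A_1$ and set $H:=F-G$.

The form $H$ is closed, and $\Box H_{\mu\nu}=0$ for $t\geq2$. By Proposition \ref{early} and the energy inequality, $H$ and $\partial_tH$ are bounded in $H^8_x$ on $[0,2]$. For $t\leq2$ and $|x|>\Lambda+4$, $H$ is the sum of $F^{\mathrm{in}}$ and the Coulomb field of $\rho_0$. The bounds of Lemma \ref{lin} on $H$ and $\alpha(H)$ therefore hold for all $t\geq1$.

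\subsection{The bootstrap assumption and its immediate consequences}

For a $2$-form, let
$$|G|_t:=|E_3(G)|+|B_3(G)|+(\E+t)|\alpha(G)|+(\E t)^{-1}|\ua(G)|.$$
Note that $G$ vanishes at $t=1$. Let $\kappa\in(0,1)$ be a constant, fixed in the next proposition in terms of $\Lambda$. Let $T>1$ be maximal such that the solution exists on $[0,T)$ and
\begin{equation}\label{BA}
|G|_t(t,x)\leq\kappa\,t^{-1}\Gamma^\delta\qquad\text{for }1\leq t<T,\quad x\in\operatorname{supp}\rho(t,\cdot).\tag{BA}
\end{equation}

\begin{Pro}\label{traj}
If $\kappa$ is small enough, then \eqref{supp} and \eqref{Fdecay} hold on the support of $f$ for $1\leq t<T$. Moreover $|x_\perp|\lesssim L^2$, and
\begin{equation}\label{adot}
\rho\lw\epsilon\,\Gamma^\delta,\qquad|\dot a|\lw t^{-1}\Gamma^{\delta-2}.
\end{equation}
The four-momentum $u=(v^0,v)$, as a function of the proper time $\sigma$, satisfies
\begin{equation}\label{acc}
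\|u\|_\Gamma\lw1,\qquad\|\partial_\sigma u\|_\Gamma\lw\E.
\end{equation}
\end{Pro}

\begin{proof}
Follow a characteristic for as long as $|v_\perp|\leq KL$ and $|k|\leq K\Gamma^{1/2}$, where $K$ is large. Then $v^0\sim_Kv^+\sim_K\Gamma$, since either $v^3\geq\Gamma/2$ or both $\Gamma$ and $|v|$ are $O_K(1)$. In particular $v^-\lesssim_KL^2/\Gamma$. We use $|H|\lesssim1/t$, \eqref{BA} and $\Gamma^\delta\leq\E+t$ in \eqref{char}-\eqref{charinv} to get
$$\frac{\dr|v_\perp|}{\dr t}\leq\frac{C+C_K\kappa}{t},\qquad|\dot k|\leq\frac{C+C_K\kappa L\Gamma^\delta}{t},$$
with $C$ independent of $K$. If $C_K\kappa\leq1$, then $|v_\perp|\lesssim L$ and $|k|\lesssim L\Gamma^\delta$ with constants independent of $K$. Choosing first $K$ and then $\kappa$, these bounds persist on $[1,T)$.

It follows that $|\dot x_\perp|\lesssim L/\Gamma$ and $0\leq\dot x^-\lesssim L^2/\Gamma^2$, which gives \eqref{supp}. Lemma \ref{lin} now yields $|\alpha(H)|\lw t^{-2}$, and \eqref{Fdecay} follows. The bounds \eqref{adot} come from $f\leq\epsilon$ and \eqref{charinv}. Finally $\partial_\sigma u=v^0\dot u$, so by \eqref{char}
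$$\|\partial_\sigma u\|_\Gamma\lw\E+|E_3|+|B_3|+\Gamma|\alpha|+\Gamma^{-1}|\ua|.$$
Each term is $\lw\E$. In particular, $\Gamma|\alpha(G)|\leq\E\Gamma^\delta/(\E+t)\leq\E$.
\end{proof}

We fix $C_1\lesssim1$ such that $\T_t:=\{x:|x^-|\leq C_1,\ |x_\perp|\leq C_1L^2\}$ contains the unit neighborhood of $\operatorname{supp}\rho(t,\cdot)$.

\section{Improvement of the bootstrap assumption}\label{Sec4}

\subsection{The retarded field}

We use the Li\'enard-Wiechert form of the Glassey-Strauss representation \cite{GS86}. Fix $(t,x)$ with $x\in\T_t$. For a particle with initial state $z\in\operatorname{supp}f_0$, let $(s,x')$ be the point where its worldline meets the backward light cone of $(t,x)$. Let $u=(v'^0,v')$ be its four-momentum there. Only particles with $s\geq1$ will contribute. Set
$$X:=(t-s,x-x'),\qquad r:=t-s=|x-x'|,\qquad R:=-\eta(X,u).$$
The flow preserves volume, and the flux through the cone is (see \cite[Lemma 9.2]{Laz} or \cite[Section 3]{OAI})
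\begin{equation}\label{flux}
\dr z=\Big(1-\frac{x-x'}{r}\cdot\hv'\Big)\dr x'\dr v'=\frac{R}{r\,v'^0}\,\dr x'\dr v'.
\end{equation}
Hence $A_{t_1}=\frac1{4\pi}\int\chi_1R^{-1}u\,f_0\,\dr z$, where $\chi_1=\chi(s/t_1)$.

Let $n$ be a constant four-vector. Differentiating $\eta(X,X)=0$ in $(t,x)$ at fixed $z$, we find that the retarded proper time $\sigma$ satisfies
\begin{equation}\label{dsigma}
\partial_n\sigma=-\frac{\eta(n,X)}R,\qquad\partial_nX=n-u\,\partial_n\sigma,\qquad\partial_nR=-\eta(n,u)-\big(1+\eta(X,\partial_\sigma u)\big)\partial_n\sigma.
\end{equation}
Consequently
\begin{equation}\label{dA}
\begin{gathered}
\partial_nA_{t_1}=\frac1{4\pi}\int\Big(\chi_1\frac{\eta(n,u)}{R^2}u-\eta(n,X)W\Big)f_0\,\dr z,\\
W:=\frac{\partial_\sigma(\chi_1u)}{R^2}+\chi_1\frac{1+\eta(X,\partial_\sigma u)}{R^3}u.
\end{gathered}
\end{equation}
The singularity at $r=0$ is of order $r^{-2}$, so the vertex does not contribute. Antisymmetrizing, with $t_1=1$,
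\begin{equation}\label{LW}
G^{\mu\nu}=-\frac1{4\pi}\int(X\wedge W)^{\mu\nu}f_0\,\dr z.
\end{equation}

\begin{Lem}\label{kernel}
Let $\gamma=\E s$. Then $R\lw\|X\|_\gamma\lw R$ and $\|W\|_\gamma\lw\E R^{-2}+R^{-3}$. Moreover, for every four-vector $V$,
$$|X\wedge V|_t\lw R\,\|V\|_\gamma.$$
\end{Lem}

\begin{proof}
The first two claims follow from \eqref{boost}, \eqref{acc} and $|\partial_\sigma\chi_1|\lesssim\E$. The components of $X\wedge V$ satisfy
$$|E_3|+|B_3|+\gamma|\alpha|+\gamma^{-1}|\ua|\lesssim\|X\|_\gamma\|V\|_\gamma.$$
As $\E\leq\gamma\leq\E t$, it only remains to bound $t|\alpha|$, and only when $t\geq C_2s$ for a large constant $C_2$. In that case, since $0\leq X^-\leq2C_1$ and $X^+X^-=|X_\perp|^2$,
\begin{equation}\label{far}
X^+\sim t,\qquad tX^-\lw|X_\perp|\lw1,\qquad R\gw t/\gamma+|X_\perp|.
\end{equation}
Thus $t|\alpha|\leq t\,(X^-+|X_\perp|/\gamma)\|V\|_\gamma\lw R\|V\|_\gamma$.
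\end{proof}

\subsection{The main integral bound}

\begin{Pro}\label{integral}
Let $c=\delta/50$. For $1\leq t<T$ and $x\in\T_t$,
$$\mathcal{I}:=\int_{\{s\geq1\}}\Big(\frac\E R+\frac1{R^2}\Big)f_0\,\dr z\lw\epsilon\,t^{-1}\Gamma^{\delta(1-c)}.$$
\end{Pro}

\begin{proof}
By \eqref{flux}, $v'^0\sim\E s$ and $R\gw|X_\perp|$, the contribution of any region of the cone is
$$\lw\int\Big(1+\frac1{|X_\perp|}\Big)\frac{\rho(s,x')}{r\,s}\,\dr x',$$
the integral being taken over that region. We have $r+s=t$ and $s\geq\max(1,t-|X^3|-|X_\perp|)$. So, for fixed $X_\perp$,
$$\int_{\{s\geq1\}}\frac{\dr X^3}{r\,s}=\frac1t\int_{\{s\geq1\}}\Big(\frac1r+\frac1s\Big)\dr X^3\lesssim\frac{L+|X_\perp|+|\log|X_\perp||}t.$$
Recall that $|X_\perp|\lw1$ and $\rho(s,\cdot)\lw\epsilon(\E s)^\delta$. The region $\{s\leq t\Gamma^{-c}\}$ therefore contributes $\lw\epsilon t^{-1}\Gamma^{\delta(1-c)}$. The region $\{|X_\perp|\leq\Gamma^{-c}\}$ contributes $\lw\epsilon t^{-1}\Gamma^{\delta-c/2}$, which is smaller.

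In the remaining region we have $R\gw\E sX^-\geq\E\,\Gamma^{-c}\,tX^-$ and $R\gw\Gamma^{-c}$. Since $X^+\leq2t$, we also have $tX^-\geq\frac12\Gamma^{-2c}$. Let
$$t_*:=\max(1,t\,\Gamma^{-1/4})\leq s,$$
and write $a(\tau)$ for the value of $a$ along the source particle at time $\tau$. By \eqref{supp} and \eqref{adot},
$$|x^--a(s)-X^-|=\frac{u^-}\E\lw\frac{\Gamma^c}t,\qquad|a(s)-a(t_*)|\lw(\E t_*)^{\delta-2}\leq\frac1t.$$
Hence $1+t|x^--a(t_*)|\lw\Gamma^{3c}\,tX^-$, and
$$\frac\E R+\frac1{R^2}\lw\frac{\Gamma^{2c}}{tX^-}\lw\frac{\Gamma^{5c}}{1+t|x^--a(t_*)|}.$$

The right-hand side depends only on the state of the particle at time $t_*$. At that time $|k|\lesssim1$ if $t_*=1$, and $|k|\lw\Gamma^{3\delta/4}$ otherwise. For fixed $(x_\perp,v)$, the variable $a$ is a translate of $-x^3$. So the image of $f_0\dr z$ under $a(t_*)$ has density $\lw\epsilon\Gamma^{3\delta/4}$, and it is supported in $\{|a|\lw1\}$. The last region thus contributes $\lw\epsilon t^{-1}\Gamma^{5c+3\delta/4}$, and $5c+3\delta/4\leq\delta(1-c)$.
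\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
By \eqref{LW}, Lemma \ref{kernel}, Proposition \ref{integral} and \eqref{small},
$$|G|_t\lesssim\epsilon\,\Gamma^{-c\delta/2}\,t^{-1}\Gamma^\delta\lesssim\epsilon_0^{c\delta/2}\,t^{-1}\Gamma^\delta\qquad\text{on }\T_t.$$
For small $\epsilon_0$, this improves \eqref{BA}. By \eqref{supp}, the momentum support is bounded on bounded time intervals. Hence $T=\infty$, and Proposition \ref{traj} gives the stated estimates.
\end{proof}

\section{Estimates for the derivatives}\label{Sec5}

From now on the solution and $\E$ are fixed, and constants may depend on them. The norms $\|\cdot\|_{\E s}$ and $\|\cdot\|_s$ are then equivalent, and \eqref{Fdecay} reads $|F|_t\lw t^{\delta-1}$. By \eqref{charinv}, on the support of $f$,
\begin{equation}\label{drift}
|\dot y|+|\dot w|+t|\dot a|\lesssim t^{2\delta-2},\qquad|k|\lesssim t^{2\delta}.
\end{equation}
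In particular $y$, $w$, $a$ and $v_\perp$ are bounded, and $|x_\perp|\lesssim L$.

\subsection{Derivatives of the field}

For $t\geq1$, define
$$D(t):=\sup_{x\in\T_t}\ \sup_{\|n\|_t\leq1}|\partial_nF|_t,\qquad\ell(t):=\log\Big(2+\sup_{s\leq t}\|\nabla_{t,x}f(s)\|_{L^\infty}\Big).$$

\begin{Pro}\label{dF}
We have $D(t)\lw t^{\delta-1}\ell(t)$. Moreover, for $1\leq t_1\leq t$, $x\in\T_t$ and any constant four-vector $V$,
\begin{equation}\label{ddA}
|\partial_3^2\,\eta(V,A_{t_1})|(t,x)\lw t^{1+\delta}\,\ell(t)\,\big(1+\sup_{s\leq t}D(s)\big)\sup_{t_1\leq s\leq t}\|V\|_s.
\end{equation}
\end{Pro}

\begin{proof}
The contribution of $H$ to $D$ is $\lw t^{-1}$ by Lemma \ref{lin}. Let $D^*(t)=\sup_{s\leq t}D(s)$. We split \eqref{LW} by means of $\chi(R/\varrho)$, where $\varrho\in(0,1)$ is kept fixed when differentiating.

\emph{The part near the vertex.} We use \eqref{flux} and take $(x-x',v')$ as variables of integration. Then $X$ and $R$ do not depend on $(t,x)$. Derivatives fall only on $f$, on the time cutoff, and on the field $F$ which appears in $\partial_\sigma u$. Since $R\geq r/(2v'^0)$, the kernel is $O(t^Cr^{-2})$ and is supported in $\{r\lesssim t\varrho\}$. This part therefore contributes $\lesssim t^C\varrho\,(e^{\ell(t)}+D^*(t))$. We choose $\varrho=t^{-C-1}e^{-\ell(t)}$.

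\emph{The remaining part.} We differentiate at fixed $z$. Let $\|n\|_t\leq1$, so that $\|n\|_s\leq t/s$. We claim that
$$|\partial_n\sigma|\lw1,\qquad t/s\lw1+R.$$
Indeed $|\partial_n\sigma|\leq\|X\|_t/R$. If $t\leq C_2s$, then $\|X\|_t\lw R$. Otherwise \eqref{far} gives $\|X\|_t\lw1$ and $R\gw t/s$. From \eqref{dsigma} we deduce
$$\|\partial_nX\|_s+|\partial_nR|\lw1+R,\qquad|\partial_nX_\perp|+s|\partial_nX^-|\lw1.$$
Differentiating \eqref{char} along the source gives $\|\partial_\sigma^2u\|_s\lw1+D(s)$. Hence
$$\|\partial_nW\|_s\lw(1+D(s))R^{-2}+R^{-4}.$$
Lemma \ref{kernel} bounds $|X\wedge\partial_nW|_t$. We also have $|\partial_nX\wedge W|_t\lw(1+R)\|W\|_s$, because the $\alpha$ component of this form satisfies
$$t|\alpha|\leq t\big(|\partial_nX^-|+s^{-1}|\partial_nX_\perp|\big)\|W\|_s\lw(t/s)\|W\|_s.$$
Finally $|\partial_n\chi(R/\varrho)|\lw1/R$. The differentiated integrand is thus supported in $\{R\geq\varrho\}$ and is
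\begin{equation}\label{dkernel}
\lw(1+D^*(t))R^{-1}+R^{-3}.
\end{equation}

By Proposition \ref{integral}, $\int R^{-1}f_0\dr z\lw t^{\delta-1}$. Where $R\leq1$ we have $t/s\lw1$, so $R$ is comparable, up to logarithms, to $\|X\|_t$. The measure $\dr x'/r$ on the light cone is Lorentz invariant. Calling $\widetilde X\in\R^3$ the spatial part of $X$ in the boosted frame, \eqref{flux} and \eqref{adot} give
$$\int_{\varrho\leq R\leq1}\frac{f_0\,\dr z}{R^3}\lw t^{\delta-1}\int_{\varrho\lw|\widetilde X|\lw1}\frac{\dr\widetilde X}{|\widetilde X|^3}\lw t^{\delta-1}\ell(t).$$
We have shown that $D(t)\lw t^{\delta-1}(\ell(t)+D^*(t))$. The coefficient tends to $0$ and $D$ is locally bounded. So $D^*\lesssim\ell$, and the first claim follows.

For \eqref{ddA}, apply the same splitting to \eqref{dA}, taking both derivatives along $n=t^{-1}e_3$. Then $\|n\|_s\lesssim1$ for all $s\in[1,t]$, and the first two $\sigma$-derivatives of $\chi_1$ are $\lw1$ uniformly in $t_1$. The above bounds show that the differentiated integrand obeys \eqref{dkernel} in the norm $\|\cdot\|_s$. It remains to contract with $V$ and to multiply by $t^2$.
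\end{proof}

\subsection{Derivatives of the distribution function}

\begin{Pro}\label{dg}
For $t\geq1$ we have $\ell(t)\lw1$, $D(t)\lw t^{\delta-1}$ and
\begin{equation}\label{lip}
|\nabla_{y,w}g|+t^{-1}|\partial_ag|\lesssim t^{3\delta},\qquad|\partial_kg|\lesssim1.
\end{equation}
\end{Pro}

\begin{proof}
Let $(\tilde y,\tilde w,\tilde a,\tilde k)$ solve the linearization of \eqref{charinv} along a characteristic in the support of $f$. Put
$$N(t):=|\tilde y|+|\tilde w|+t|\tilde a|+t^{-1}|\tilde k|.$$
As functions of $(y,w,ta,k/t)$, the quantities $x_\perp$, $tx^-$, $v_\perp$, $tv^-$, $\theta$, $(v^+/t)^{\pm1}$ and $(v^0/t)^{\pm1}$ have gradients $\lw1$. In particular, the variation $n$ of the position satisfies $\|n\|_t\lw N$. By \eqref{charinv}, the quantities $t\dot y$, $t\dot w$, $t^2\dot a$ and $\dot k$ are linear in $(E_3,B_3,t\alpha,\ua/t)$. Their coefficients, and the gradients of these coefficients, are $\lw1$. Therefore
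\begin{equation}\label{jacobi}
|\dot{\tilde y}|+|\dot{\tilde w}|+t|\dot{\tilde a}|+t^{-1}|\dot{\tilde k}|\lw t^{-1}\big(|F|_t+D(t)\big)N\lw t^{\delta-2}\ell(t)N.
\end{equation}
Integrating backwards gives $N(1)\leq t\,N(t)\exp(C\int_1^t\tau^{2\delta-2}\ell(\tau)\dr\tau)$. Since $g$ is transported, and $\partial_tf$ is given by \eqref{VM1}, we obtain
$$\ell(t)\lesssim\log(2+t)+\int_1^t\tau^{2\delta-2}\ell(\tau)\,\dr\tau.$$
By Gr\"onwall's inequality $\ell\lw1$. The right-hand side of \eqref{jacobi} is then $\lesssim t^{2\delta-2}N$.

Now fix $t$ and suppose that $|\tilde y|+|\tilde w|+t|\tilde a|\leq1$ and $|\tilde k|\leq t^{3\delta}$ at time $t$. For $1\leq s\leq t$, let $m(s):=N(s)/(1+t^{3\delta}/s)$. By \eqref{jacobi},
\begin{align*}
\big(|\tilde y|+|\tilde w|+s|\tilde a|\big)(s)&\leq\Big(1+\frac{t^{3\delta}}s\Big)\Big(1+C\int_s^t\tau^{2\delta-2}m(\tau)\,\dr\tau\Big),\\
|\tilde k|(s)&\leq t^{3\delta}\Big(1+C\int_s^t\tau^{-1-\delta}m(\tau)\,\dr\tau\Big).
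\end{align*}
Hence $m(s)\leq2+C\int_s^t\tau^{-1-\delta}m\,\dr\tau$, so $m\lesssim1$ and $N(1)\lesssim t^{3\delta}$. This implies \eqref{lip}.
\end{proof}

\section{Modified scattering for the distribution function}\label{Sec6}

\subsection{Convergence of the marginal}

\begin{Pro}\label{marginal}
There is a compactly supported $Q\in C^{1/4}(\R^5)$ such that $h:=\int g\,\dr k$ satisfies $\|h(t)-Q\|_{L^\infty}\lesssim t^{-2/5}$. Moreover, for $t\geq1$,
\begin{equation}\label{fQ}
\int_\R f(t,x,v)\,\dr v^3=Q\big(x_\perp-\Sigma(t)\,t^{ib}v_\perp,\ t^{ib}v_\perp,\ x^-\big)+O(t^{-1/4}).
\end{equation}
The integral and the leading term both vanish unless $|v_\perp|+|x^-|\lesssim1$ and $|x_\perp|\lesssim L$.
\end{Pro}

\begin{proof}
Fix a large $t$ and $t'\in[t,2t]$, and use the variables $(y,w,ta)$. By \eqref{drift} and \eqref{lip}, both $h(t)$ and $h(t')$ are $O(t^{2\delta})$ and have Lipschitz constant $O(t^{5\delta})$. Between the two times each particle moves by $O(t^{2\delta-1})$.

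Mollify at scale $t^{-1/2}$. This changes $h(t)$ and $h(t')$ by $O(t^{5\delta-1/2})$. The two mollified functions differ by $O(t^{1/2}\,t^{2\delta-1}\|h(t)\|_{L^\infty})$. Thus $|h(t')-h(t)|\lesssim t^{5\delta-1/2}$, and dyadic summation gives the limit $Q$. For two points at distance $d\leq1$ in the variables $(y,w,a)$, the values of $Q$ differ by $O(t^{-2/5}+t^{6/5}d)$. Taking $t=d^{-5/8}$ gives the H\"older bound.

For bounded $v_\perp$ and $|k|\lesssim t^{2\delta}$ we have
$$\theta=\log t+O(t^{2\delta-1}),\qquad v^-=\frac{1+|v_\perp|^2}{2\E t}+O(t^{2\delta-2}).$$
By \eqref{lip}, dropping these two errors in \eqref{inv} changes $\int f\dr v^3$ by $O(t^{-1/2})$. What remains is a value of $h(t)$. We replace $h(t)$ by $Q$, and remove the $O(1/t)$ shift in $a$ by H\"older continuity.
\end{proof}

We set $\lambda(a):=\int Q\,\dr y\dr w$. In the next two subsections $t$ is large and $(x,v)\in\operatorname{supp}f(t)$.

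\subsection{Asymptotic profile of the potential}

\begin{Pro}\label{pot}
There is $\Phi\in C^{1/5}_{\mathrm{loc}}(\R)$ such that, with $d:=|x_\perp-y'-\Sigma(t)w'|$,
$$A^3(t,x)=\frac1{4\pi}\int\log\Big(\frac t{d^2}\Big)Q(y',w',x^-)\,\dr y'\dr w'+\Phi(x^-)+O(t^{-1/5}).$$
\end{Pro}

\begin{proof}
On the backward cone, $\dr x'/r=\dr X_\perp\dr X^+/X^+$ and $X^-=|X_\perp|^2/X^+$. Only $X^-\lesssim1$ and $|X_\perp|\lw1$ matter. There $s=s_0+O(1)$, with $s_0:=t-X^+/2$.

The range $s_0\leq t^{1/2}$ contributes $\lw t^{\delta-1/2}$. In the other range, \eqref{fQ} gives
$$j^3(s,x')=\int Q\big(x'_\perp-\Sigma(s_0)w',w',x^--X^-\big)\dr w'+O(s_0^{-1/4}),$$
and the error contributes $\lw t^{-1/4}$. For fixed $(X^+,w')$, we substitute $y'=x'_\perp-\Sigma(s_0)w'$. Since $|\Sigma(t)-\Sigma(s_0)|\lesssim\log(t/s_0)\lw X^+/t$, we have $|X^--d^2/X^+|\lw1/t$. Using the H\"older continuity of $Q$, the local integrability of $\log d$ in $y'$, and the variable $\xi=d^2/X^+$, we get
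$$A^3=\frac1{4\pi}\int\int_{d^2/2t}^\infty Q(y',w',x^--\xi)\frac{\dr\xi}\xi\,\dr y'\dr w'+O(t^{-1/5}).$$
This is the claim, with
$$4\pi\Phi(a):=\lambda(a)\log2+\int_0^\infty\big(\lambda(a-\xi)-\lambda(a)\mathbf{1}_{\xi<1}\big)\frac{\dr\xi}\xi.$$
The regularity of $\Phi$ follows from $\lambda\in C^{1/4}_c$.
\end{proof}

\subsection{The canonical momentum}

Let $\Psi(\beta):=(A^0-\hv\cdot\vec A)(t,x+\beta e_3)$, with $(t,x,v)$ fixed. By Lemma \ref{lin}, the third component of the Lorentz force of $F^{\mathrm{in}}$ is $\lw t^{-2}$. Writing the rest of the force in terms of $A$, we obtain along a characteristic
\begin{equation}\label{canon}
\frac{\dr}{\dr t}\big(k+A^3\big)=-\Psi'(0)+O(t^{-3/2}).
\end{equation}

\begin{Pro}\label{wake}
We have $\Psi'(0)=\dfrac{\lambda(x^-)}{4\pi t}+O(t^{-1-1/100})$.
\end{Pro}

\begin{proof}
Let $t_1:=t^{49/50}$. Write $\Psi=\Psi_0+\Psi_1$, where $\Psi_1$ is the contribution of $A_{t_1}$.

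\emph{Early sources.} With $\zeta(s):=1-\chi(s/t_1)$,
$$\Psi_0'(0)=\frac1{4\pi}\int\zeta(s)\,(\partial_3\rho-\hv\cdot\partial_3j)(s,x')\,\frac{\dr x'}r.$$
On the support of the integrand, $-C\leq s\leq2t_1$ and $|X_\perp|\lw1$. Let $\omega:=(x-x')/r$. Then
$$|\omega_\perp|+|\hv_\perp|\lw t^{-1},\qquad|1-\omega^3|+|1-\hv^3|\lw t^{-2},$$
and $\dr x'\sim\dr X_\perp\dr s$. For a source of velocity $\hv'$, with $\hv'=0$ when $s<0$, it follows that $|(\omega-\hv)\cdot\hv'|\lw(t\langle s\rangle)^{-1}$ and $1-\omega\cdot\hv'\lw\langle s\rangle^{-2}$. Hence
$$\Big|\frac{1-\hv\cdot\hv'}r-\frac{1-\omega\cdot\hv'}t\Big|\lw\frac1{t^2\langle s\rangle}.$$
By \eqref{drift} and \eqref{lip}, $\int|\partial_3f|\dr v'\lesssim\langle s\rangle^{1+5\delta}$. Up to an error $\lw t^{-2}t_1^{1+5\delta}\leq t^{-1.015}$, we thus have
$$4\pi t\,\Psi_0'(0)=\int\zeta(s)\,(\partial_3\rho-\omega\cdot\partial_3j)(s,x')\,\dr x',$$
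where the error refers to $\Psi_0'(0)$.

Set $M(s):=\int_{|x'-x|<t-s}\partial_3\rho(s,x')\,\dr x'$. It vanishes for very negative $s$. Since $\partial_3J$ is conserved, the last integral equals $-\int\zeta M'\dr s=\int\zeta'M\,\dr s$. For $t_1\leq s\leq2t_1$, integration in $x'^3$ and \eqref{fQ} give
$$M(s)=-\int\rho\Big(s,x'_\perp,x^3-\sqrt{(t-s)^2-|X_\perp|^2}\Big)\dr x'_\perp=-\lambda(x^-)+O(t^{-1/5}).$$
Here we used that $|x'^--x^-|\lw1/t$ at these points. As $\int\zeta'=-1$, we conclude that $\Psi_0'(0)=\lambda(x^-)/(4\pi t)+O(t^{-1-1/100})$.

\emph{Late sources.} We have
$$\Psi_1(\beta)=\frac1{4\pi}\int\!\!\int\chi(s/t_1)\,(1-\hv\cdot\hv')\,f(s,x'+\beta e_3,v')\,\dr v'\frac{\dr x'}r.$$
Here $1-\hv\cdot\hv'=O(t_1^{-2})$. Replacing $v'^3$ by $\E s$ in this factor changes it by $O(t_1^{-3}t^{2\delta})$. We can then integrate in $v'^3$ and use \eqref{fQ}. Since $\int\dr x'/r\lw1$ over $\{|X_\perp|\lw1,\ r\leq t\}$, this yields
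$$|\Psi_1(\beta)-\Psi_1(0)|\lw t_1^{-9/4}=t^{-2.205}\qquad\text{for }|\beta|\leq1/t.$$
On the other hand $\|(1,\hv)\|_s\lesssim1/s$ for $s\leq t$. So \eqref{ddA} and Proposition \ref{dg} give $|\Psi_1''|\lw t^{1+\delta}/t_1=t^{0.021}$ on the same interval. Taylor's formula with $\beta=t^{-1.1}$ shows that $|\Psi_1'(0)|\lw t^{-1.105}+t^{-1.079}$.
\end{proof}

\begin{Cor}\label{kconv}
Let $3\leq t\leq t'\leq2t$. Along any characteristic in the support of $f$, the quantity $k-\C(\cdot,y,w,a)$ varies by $O(t^{-1/100})$ between the times $t$ and $t'$.
\end{Cor}

\begin{proof}
We may assume that $t$ is large. We have $x^-=a+O(1/t)$ and $x_\perp=y+\Sigma(t)w+O(t^{2\delta-1})$. For $|x_\perp|\lesssim L$, the function $\int Q(y',w',a)\log d\,\dr y'\dr w'$ is Lipschitz in $x_\perp$ and $\frac14$-H\"older in $a$, with constants $\lw1$. Proposition \ref{pot} therefore gives
$$A^3+\frac{\lambda(a)}{4\pi}\log t=-\C(t,y,w,a)+\Phi(a)+O(t^{-1/5}).$$
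It remains to integrate \eqref{canon}, using Proposition \ref{wake} and \eqref{drift}.
\end{proof}

\subsection{Convergence along the modified characteristics}

By \eqref{drift} and Corollary \ref{kconv}, $g_\C(t)$ is supported in a fixed compact set. Let $t'\in[t,2t]$, and suppose that $g_\C(t',y,w,a,k)\neq0$. Follow the characteristic through $(y,w,a,k+\C(t',y,w,a))$ from time $t'$ back to time $t$. By \eqref{drift}, Corollary \ref{kconv} and the H\"older continuity of $\C$, it reaches a point which differs from $(y,w,a,k+\C(t,y,w,a))$ by
$$O(t^{2\delta-1})\text{ in }(y,w),\qquad O(t^{2\delta-2})\text{ in }a,\qquad O(t^{-1/100})\text{ in }k.$$
Since $g$ is constant along it, \eqref{lip} gives $|g_\C(t')-g_\C(t)|\lesssim t^{-1/100}$ at $(y,w,a,k)$. If $g_\C(t,y,w,a,k)\neq0$, we exchange the roles of $t$ and $t'$.

Summing dyadically, $g_\C(t)$ converges uniformly at the rate $t^{-1/100}$ to some $f_\infty\in C_c(\R^6)$. As $\int g_\C\,\dr k=h$, we have $\int f_\infty\dr k=Q$. This proves the first statement of Theorem \ref{Th2}. The second follows by integrating \eqref{fQ} in $v_\perp$.

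\section{The energy of the system}\label{Sec7}

Since $v^0-\E x^3=k+\E a$, conservation of energy takes the form
$$\frac{\dr}{\dr t}\bigg(\frac12\int|F|^2\,\dr x+\int(k+\E a)\,g\,\dr y\dr w\dr a\dr k\bigg)=0.$$
As $g_\C$ has bounded support and $\|h-Q\|_{L^\infty}\lesssim t^{-2/5}$,
$$\frac12\int|F|^2\,\dr x=-\int\C\,Q\,\dr y\dr w\dr a+O(1).$$
Because $|\Sigma(t)|\lesssim\log t$, \eqref{defC} gives $\C=-\frac{\lambda(a)}{2\pi}\log t+O(\log\log t)$ on compact sets. This completes the proof of Theorem \ref{Th2}, and hence of Theorem \ref{Th0}.

We end with the one statement that we can prove without any relation between $f_0$ and $\E$. It is the only place where the existence theorem of \cite{OAI} is used. That theorem gives a global smooth solution, with momentum support bounded on bounded time intervals, whenever $0\leq f_0\in C_c^\infty$ and the initial fields satisfy the constraints, lie in $L^2$ and are bounded together with all their derivatives.

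\begin{Pro}\label{runaway}
For every $\E>0$ and all data satisfying \eqref{hyp},
$$\int_0^\infty\!\!\int(1-\hv^3)f\,\dr x\dr v\,\dr t\leq\frac1\E\bigg(\int v^-f_0\,\dr x\dr v+\int|F_0|^2\,\dr x\bigg).$$
In particular, $t-x^3$ has a finite limit along $f_0$-almost every characteristic.
\end{Pro}

\begin{proof}
The solution is global by \cite[Theorem 1.1]{OAI} and finite speed of propagation. Subtracting the balance of the third component of momentum from the balance of energy gives
$$\frac{\dr}{\dr t}\bigg(\int v^-f\,\dr x\dr v+\frac12\int\big(|\alpha|^2+E_3^2+B_3^2\big)\dr x\bigg)=-\E\int(1-\hv^3)f\,\dr x\dr v.$$
The quantity in parentheses is nonnegative, and $\dot x^-=1-\hv^3$.
\end{proof}

Whether the conclusions of Theorem \ref{Th2} hold in this generality remains open.

\end{document}
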